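\documentclass[12pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem*{ProblemA}{Problem A}
\newtheorem*{ProblemB}{Problem B}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\wh}{\widehat}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\title{Grothendieck's theorem fails for the polydisc algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

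\begin{abstract}
We show that, for $n\ge 8$, there is a bounded operator from the polydisc algebra $A(\D^n)$ to $\ell^1$ which does not factor through a Hilbert space, and that the dual of $A(\D^n)$ does not have cotype $2$. The same is true of $H^\infty(\D^n)$. This gives a negative answer to the question of whether Bourgain's 1984 theorems on the disc algebra extend to all polydiscs.

By the same method we prove that Maurey's theorem on operators with values in spaces of finite cotype fails for $A(\D^n)$ as soon as $n\ge4$. The remaining low dimensions are left open.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
By Parseval's identity, every continuous function on the circle satisfies
\begin{equation}\label{eq:classical}
\sum_{k\in\Z}|u_k\wh f(k)|\le \norm{u}_{\ell^2}\norm{f}_\infty .
\end{equation}
It is classical that no weight outside $\ell^2$ admits such an estimate. Grothendieck's theorem shows that this has little to do with Fourier coefficients. If $X=C(\Omega)$ with $\Omega$ compact, then
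\begin{equation}\label{eq:GT}
\text{every bounded operator from $X$ to $\ell^1$ is $2$-summing.}
\end{equation}
In particular, every such operator factors through a Hilbert space. A closely related fact is that
\begin{equation}\label{eq:cotype}
\text{$X^*$ has cotype $2$.}
\end{equation}
Maurey later treated more general targets: for $2\le q<r<\infty$,
\begin{equation}\label{eq:maurey}
\begin{gathered}
\text{every bounded operator from $X$}\\
\text{to a space of cotype $q$ is $r$-summing.}
\end{gathered}
\end{equation}
We refer to \cite{DJT,Pisier} for these results.

The strength of such statements in Fourier analysis was recently demonstrated by Saucedo and Tikhonov \cite{ST}. They proved that every Fourier inequality between rearrangement-invariant spaces, or with monotone weights, follows from the $L^1\to L^\infty$ and $L^2\to L^2$ bounds. Their proof reduces the general case to operators from a weighted $L^\infty$ to a weighted $L^1$. These are factored through $L^2$, and the resulting estimate is tested by means of translations.

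For analytic functions the theory is much harder. Paley \cite{Paley} showed that the condition $u\in\ell^2$ remains necessary when \eqref{eq:classical} is restricted to $k\ge0$ and to $f$ in the disc algebra $A(\D)$. Half a century later, Bourgain \cite{BourgainActa} proved that \eqref{eq:GT}, \eqref{eq:cotype} and \eqref{eq:maurey} all hold for $X=A(\D)$. Other proofs and further developments can be found in \cite{GK,KislyakovSurvey,Pisier}.

\subsection{Statement of the problem}
Bourgain's theorem leads to the following well-known question.

\begin{ProblemA}
Do Grothendieck's theorem \eqref{eq:GT} and the cotype property \eqref{eq:cotype} hold for the polydisc algebras $A(\D^n)$?
\end{ProblemA}

To the best of our knowledge, no case with $n\ge2$ has been decided. Let us comment on what is known.
\\
1. Some properties of the disc algebra hold in every dimension. Bourgain proved that $A(\D^n)$ has the Dunford--Pettis property \cite{BourgainDP} and a weakly sequentially complete dual \cite{BourgainWSC}.
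\\
2. The algebras $A(\D^n)$ are pairwise non-isomorphic \cite{BourgainDim}; see \cite{MP} for the comparison with $A(\D)$. These results do not decide Problem A.
\\
3. For the bidisc there is positive evidence. Kislyakov \cite{Kislyakov81} extended Paley's theorem to $A(\D^2)$. Kislyakov and Xu \cite{KX} proved that the Hardy spaces of the bidisc interpolate up to the endpoint $H^\infty$, and in one variable the weighted form of this fact yields Bourgain's theorem.
\\
4. The Schwarz lemma gives $\sum_{j=1}^n|\partial_jF(0)|\le\norm{F}_\infty$. Hence the constants in \eqref{eq:GT} and \eqref{eq:cotype} grow at least like $\sqrt n$, and both properties fail in infinitely many variables. The difficulty is to obtain unbounded constants while $n$ stays fixed.

Our main result, Theorem \ref{th:main}, shows that both parts of Problem A have a negative answer for $n\ge8$.

As in \cite{ST}, we work in the extreme case $L^\infty\to L^1$, where a factorization would reduce any inequality to a weighted $L^2$ estimate. We also use two devices with analogues in that paper: translations, which turn a single test into a supremum of tests, and the superposition of tests living on lacunary scales. In \cite{ST} such tools show that no inequality goes beyond the $L^2$ theory. Here they produce an inequality for analytic functions that does. The additional ingredient is a model for functions of four variables, described in Section \ref{sec:model}.

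\subsection{Notation}
All spaces are complex, and every torus carries its normalized Haar measure. We write $X_n$ for either of the spaces $A(\D^n)$ and $H^\infty(\D^n)$, regarded as subspaces of $L^\infty(\T^n)$. The unit vectors of $\Z^N$ are denoted by $e_1,\dots,e_N$. Products and conjugates of points of $\T^N$ are taken coordinatewise. For $0<q<2$ we put $1/q^\sharp=1/q-1/2$.

An operator $T:X\to Y$ is $r$-summing if
\[
\Big(\sum_i\norm{Tf_i}^r\Big)^{1/r}\le C\sup_{\norm{\phi}_{X^*}\le1}\Big(\sum_i|\phi(f_i)|^r\Big)^{1/r}
\]
for all finite families $(f_i)$ in $X$. The best constant $\pi_r(T)$ is non-increasing in $r$. A space $Y$ has cotype $q$ if
\[
\Big(\sum_i\norm{y_i}^q\Big)^{1/q}\le C\,\E\Big\|\sum_i\varepsilon_iy_i\Big\|
\]
for all finite families, where the $\varepsilon_i$ are independent random signs. It has the Orlicz property if this holds for $q=2$ with the expectation replaced by the maximum over all signs. Thus cotype $2$ implies the Orlicz property.

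The symbol $\lesssim_r$ indicates an inequality up to a constant depending only on $r$.

\subsection{Main results}

\begin{theorem}\label{th:main}
Let $n\ge8$, $m\ge2$ and $K=4^m$. There exist analytic polynomials $p_1,\dots,p_K$ in $n$ variables and linear functionals $\phi_1,\dots,\phi_K$, each depending on finitely many Taylor coefficients, with the following properties:
\begin{enumerate}[label=(\roman*)]
\item $\norm{p_b}_\infty\le1$ and $|\phi_b(p_b)|\ge\frac12$ for every $b$;
\item for every $F\in H^\infty(\D^n)$,
\begin{equation}\label{eq:main}
\sum_{b=1}^K|\phi_b(F)|\le 8\sqrt{\frac{K}{\log m}}\,\norm{F}_\infty,
\qquad
\sum_{b=1}^K|\phi_b(F)|^2\le\norm{F}_\infty^2 .
\end{equation}
\end{enumerate}
\end{theorem}

The second estimate in \eqref{eq:main} gives the first with $\sqrt K$ on the right-hand side. On $C(\T^n)$ and on $A(\D)$, property (i) makes it impossible to improve this by more than a constant. The gain of $\sqrt{\log m}$, which is of order $\sqrt{\log\log K}$, solves Problem A.

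\begin{corollary}\label{cor:main}
Let $n\ge8$.
\begin{enumerate}[label=(\roman*)]
\item The space $X_n^*$ does not have the Orlicz property, and hence does not have cotype $2$. The same holds for the predual of $H^\infty(\D^n)$.
\item For every $0<q<2$ there is a bounded operator $X_n\to\ell^q$ which does not factor through a Hilbert space. In particular, \eqref{eq:GT} fails.
\item There is a bounded operator $X_n^*\to\ell^2$ which is not $1$-summing.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not settle Problem A for $2\le n\le7$. Also, the gain in \eqref{eq:main} is smaller than any power of $K$, so it does not rule out that $X_n^*$ has cotype $q$ for $q>2$.
\end{remark}

\subsection{Applications}
The same model lets us address the third of Bourgain's results.

\begin{ProblemB}
Does Maurey's theorem \eqref{eq:maurey} hold for $A(\D^n)$?
\end{ProblemB}

For $q>2$ four variables are enough to give a negative answer, and no finite value of $r$ works; see Theorem \ref{th:maurey}. We also show that, for $n\ge8$, there is a bounded bilinear form on $A(\D^n)$ with no bounded extension to $C(\T^n)$, and that $X_n$ is not a quotient of a $C^*$-algebra.

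\subsection{Structure of the article}
Section \ref{sec:aux} lists the known results that we need. In Section \ref{sec:model} we introduce the model, transfer it to the polydisc, and prove two estimates for first-order coefficients. Theorem \ref{th:main} is proved in Section \ref{sec:proof}, first in the model and then on the polydisc. Section \ref{sec:appl} contains the proof of Corollary \ref{cor:main}, the solution to Problem B, and the remaining applications.

\section{Auxiliary results}\label{sec:aux}

\subsection{Khinchin's inequality}
\begin{lemma}[{see \cite[Chapter 1]{DJT}}]\label{lem:khinchin}
For $0<r<\infty$ and complex numbers $c_1,\dots,c_N$, the quantities $(\E|\sum_j\varepsilon_jc_j|^r)^{1/r}$ and $(\sum_j|c_j|^2)^{1/2}$ are comparable, with constants depending only on $r$.
\end{lemma}

The signs may be replaced by the coordinates $u_j$ of a random point of $\T^N$, since $(\varepsilon_ju_j)$ has the same law as $(u_j)$.

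\subsection{Factorization}
\begin{theorem}[{Maurey \cite{Maurey}; see also \cite[Theorem 2.7]{ST}}]\label{th:fact}
Let $0<q<2$, let $Y$ be a Banach space, and let $V:Y\to\ell^q$ be a linear operator such that
\begin{equation}\label{eq:maureycond}
\Big\|\Big(\sum_i|Vy_i|^2\Big)^{1/2}\Big\|_q\le C\Big(\sum_i\norm{y_i}^2\Big)^{1/2}
\end{equation}
for all finite families in $Y$. Then there are a sequence $g\ge0$ with $\norm{g}_{q^\sharp}\le1$ and an operator $S:Y\to\ell^2$ with $\norm S\le C$ such that $Vy=g\cdot Sy$ for all $y$.
\end{theorem}

If $Y$ is a Hilbert space, every bounded $V$ satisfies \eqref{eq:maureycond}. Indeed, by Lemma \ref{lem:khinchin} the left-hand side is comparable to $(\E\|V\sum_i\varepsilon_iy_i\|_q^q)^{1/q}$, which is at most $\norm V(\sum_i\norm{y_i}^2)^{1/2}$.

\begin{theorem}[{Pietsch; see \cite[Chapter 2]{DJT}}]\label{th:pietsch}
Let $X$ be a closed subspace of $C(\Omega)$, with $\Omega$ compact, and let $T$ be an $r$-summing operator on $X$, $1\le r<\infty$. Then there is a probability measure $\nu$ on $\Omega$ such that $\norm{Tf}\le\pi_r(T)\norm f_{L^r(\nu)}$ for all $f\in X$.
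\end{theorem}

Applying this to the dual ball, one sees that every $2$-summing operator factors through a Hilbert space.

\section{Estimates for first-order coefficients}\label{sec:model}

This section has three parts. First we define a space of functions on a torus of large dimension and show that its first-order coefficients are local. Then we prove that this space is almost complemented in the algebra of the four-dimensional polydisc, whatever the dimension of the torus. Finally, we bound the first-order coefficients of a function whose conditional expectations are small at many scales.

\subsection{The model}
For $N,d\ge1$ let $G_{N,d}=(\T\times\T^d)^N$. Its points are written $(u,y)$, with $u_j\in\T$ and $y_j\in\T^d$ for $1\le j\le N$. Its characters are $u^\alpha y^\beta$, with $\alpha_j\in\Z$ and $\beta_j\in\Z^d$. We call the index $j$ \emph{active} for $(\alpha,\beta)$ if $(\alpha_j,\beta_j)\neq0$.

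\begin{definition}
The set $\cC_{N,d}$ consists of $0$ and of those $(\alpha,\beta)\ne0$ for which $\alpha_j>0$ both at the smallest and at the largest active index. We write $\cA_{N,d}$ for the space of continuous functions on $G_{N,d}$ with spectrum in $\cC_{N,d}$.
\end{definition}

Monomials whose first and last exponents are positive occur in Fournier's construction of analytic functions with prescribed lacunary coefficients \cite{Fournier}. What matters here is the effect of this condition on the parameters $y_j$.

For an interval $I\subset\{1,\dots,N\}$, let $\E_IF$ be the average of $F$ over the variables $u_j$ with $j\notin I$. No average is taken in $y$.

\begin{lemma}\label{lem:local}
Let $F\in\cA_{N,d}$.
\begin{enumerate}[label=(\roman*)]
\item The function $\E_IF$ does not depend on the variables $y_j$ with $j\notin I$.
\item For every $j$ and $y$ we have $\int F(u,y)u_j\,du=0$.
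\item The function $F_j=\int F(u,y)\overline{u_j}\,du$ depends only on $y_j$, and
\begin{equation}\label{eq:supinside}
\sum_{j=1}^N\sup_{y_j}|F_j(y_j)|^2\le\norm F_\infty^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By Fej\'er's theorem, it suffices to check (i) and (ii) for characters. Let $0\ne(\alpha,\beta)\in\cC_{N,d}$. If $\alpha_j\neq0$ for some $j\notin I$, then $\E_I$ annihilates the character. Otherwise the smallest and the largest active index both lie in $I$. Since $I$ is an interval, $\beta_j=0$ for $j\notin I$. This proves (i). Item (ii) holds because no element of $\cC_{N,d}$ has $\alpha=-e_j$.

Item (i) with $I=\{j\}$ shows that $F_j$ depends only on $y_j$. Bessel's inequality in $u$ gives $\sum_j|F_j(y_j)|^2\le\norm F_\infty^2$ for every $y$. The variables $y_j$ can be chosen independently of each other, and \eqref{eq:supinside} follows.
\end{proof}

\subsection{Transference to the polydisc}
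The next lemma combines lexicographic orders, as in \cite{HL}, with the standard lacunary substitution, as in \cite{BourgainUMD}.

\begin{lemma}\label{lem:transfer}
Let $G=\prod_{i=1}^sG_{N_i,d_i}$ and $\cC=\prod_{i=1}^s\cC_{N_i,d_i}$, and let $\cA$ be the space of continuous functions on $G$ with spectrum in $\cC$. Let $n\ge4s$. For every finite set $\mathcal F\subset\cA$ and every $\varepsilon>0$ there are linear contractions
\[
P:\cA\to A(\D^n),\qquad Q:H^\infty(\D^n)\to\cA
\]
such that $\norm{QPf-f}_\infty\le\varepsilon$ for $f\in\mathcal F$. Moreover, $P$ takes values in the polynomials, and $QF$ depends on finitely many Taylor coefficients of $F$.
\end{lemma}

\begin{proof}
We begin with one factor $G_{N,d}$. For a positive integer $M$, consider the four linear forms
\begin{align*}
L^{\pm}(\alpha,\beta)&=\sum_{j=1}^NM^{(d+1)j}\Big(\alpha_jM^d\pm\sum_{k=1}^d\beta_{j,k}M^{d-k}\Big),\\
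\widetilde L^{\pm}(\alpha,\beta)&=\sum_{j=1}^NM^{(d+1)(N-j)}\Big(\alpha_jM^d\pm\sum_{k=1}^d\beta_{j,k}M^{d-k}\Big).
\end{align*}
In each of them all the powers of $M$ are distinct. Fix $(\alpha,\beta)\neq0$, let $j$ be its largest active index, and let $M$ be large. If $\alpha_j\ne0$, then $L^+$ and $L^-$ both have the sign of $\alpha_j$. If $\alpha_j=0$, they are non-zero and have opposite signs. The forms $\widetilde L^\pm$ behave in the same way with respect to the smallest active index. Therefore none of the four forms vanishes at $(\alpha,\beta)$, and all four are positive exactly when $(\alpha,\beta)\in\cC_{N,d}$.

We take these four forms for each of the $s$ factors and complete the list with zeros. This gives a homomorphism $\Theta_M:\wh G\to\Z^n$ with the following property: for each fixed $\gamma\ne0$ and all large $M$,
\begin{equation}\label{eq:theta}
\Theta_M\gamma\ne0,\qquad\text{and}\qquad \Theta_M\gamma\in\Z_{\ge0}^n\iff\gamma\in\cC .
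\end{equation}

Let $\Phi$ be a Fej\'er kernel on $G$ such that $\norm{\Phi*\Phi*f-f}_\infty\le\varepsilon$ for $f\in\mathcal F$. Its spectrum $\Sigma$ is finite and contains $0$. Fix $M$ so that \eqref{eq:theta} holds for all non-zero $\gamma\in\Sigma-\Sigma$, and write $\Theta=\Theta_M$. Denote by $\chi_\gamma$ the character of $G$ associated with $\gamma$, and let $\pi:\T^n\to G$ be the homomorphism given by $\chi_\gamma(\pi(z))=z^{\Theta\gamma}$. Define
\begin{align*}
Pf&=(\Phi*f)\circ\pi,\\
QF(x)&=\int_{\T^n}F(z)\,\Phi\big(x\,\pi(z)^{-1}\big)\,dz=\sum_{\gamma\in\Sigma}\wh\Phi(\gamma)\wh F(\Theta\gamma)\chi_\gamma(x).
\end{align*}
Clearly $P$ is a contraction, and $Pf$ is an analytic polynomial by \eqref{eq:theta}. The operator $Q$ has a non-negative kernel, and $Q1=1$ by \eqref{eq:theta}, so it is also a contraction. If $F$ is analytic, then $\wh F(\Theta\gamma)=0$ for $\gamma\in\Sigma\setminus\cC$, whence $QF\in\cA$. Finally, $\Theta$ is injective on $\Sigma$, so that $QPf=\Phi*\Phi*f$.
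\end{proof}

\subsection{A superposition of Riesz products}
Let $K=4^m$. For $0\le l\le2m$, let $\cD_l$ be the partition of $\{1,\dots,K\}$ into consecutive intervals of length $2^l$. For $h\in C(\T^K)$, let $\E_Ih$ be the average of $h$ over the coordinates outside $I$, and put
\[
B_l(h)=\Big(\sum_{I\in\cD_l}\norm{\E_Ih}_\infty^2\Big)^{1/2}.
\]
In particular, $B_{2m}(h)=\norm h_\infty$. A bound on a single $B_l(h)$ only gives $\sum_b|\wh h(e_b)|\le\sqrt K B_l(h)$. We show that a bound at many scales gives more. The phenomenon is related to the law of the iterated logarithm.

\begin{lemma}\label{lem:riesz}
Let $m\ge2$, $K=4^m$, and let $h\in C(\T^K)$ satisfy $\wh h(-e_b)=0$ for all $b$. Then
\[
\sum_{b=1}^K|\wh h(e_b)|\le\sqrt{\frac{K}{2\log m}}\,\Big(\frac4m\sum_{l=m+1}^{2m}B_l(h)+7B_{2m}(h)\Big).
\]
\end{lemma}

\begin{proof}
Translating $h$ does not change the numbers $B_l(h)$, so we may assume that $\wh h(e_b)\ge0$ for all $b$. Then
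\[
\sum_b|\wh h(e_b)|=\int_{\T^K}hZ,\qquad\text{where } Z(w)=\sum_b(w_b+\overline{w_b}).
\]
Put $\lambda=\sqrt{2\log m}$ and $\theta_l=\lambda2^{-l/2}$ for $m<l\le2m$. Note that $\theta_l\le1$. For $I\in\cD_l$ define
\[
\rho_I(w)=\frac2{\theta_l}\Big(\prod_{b\in I}(1+\theta_l\operatorname{Re}w_b)-1\Big).
\]
The product is non-negative and has mean one, so $\norm{\rho_I}_1\le4/\theta_l$. Since $\rho_I$ depends only on the coordinates in $I$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:rho}
\Big|\sum_{I\in\cD_l}\int h\rho_I\Big|\le\frac4{\theta_l}\sum_{I\in\cD_l}\norm{\E_Ih}_\infty\le\frac{4\sqrt K}{\lambda}B_l(h).
\end{equation}

Expanding the products, we obtain
\begin{equation}\label{eq:expand}
\sum_{I\in\cD_l}\rho_I=Z+R_l,\qquad R_l(w)=\sum_\gamma(\theta_l/2)^{|\gamma|-1}w^\gamma .
\end{equation}
Here $\gamma$ runs over the vectors in $\{-1,0,1\}^K$ whose support has $|\gamma|\ge2$ elements and lies in a single interval of $\cD_l$. By orthogonality,
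\[
\norm{R_l}_2^2\le\frac K{2^l}\cdot\frac4{\theta_l^2}\Big(1+\frac{\theta_l^2}2\Big)^{2^l}\le\frac{4K}{\lambda^2}e^{\lambda^2/2}=\frac{4Km}{\lambda^2}.
\]

We claim that the remainders are almost orthogonal. Fix $\gamma$. Once $\wh{R_l}(\gamma)$ is non-zero, it is multiplied by $2^{-(|\gamma|-1)/2}\le2^{-1/2}$ each time $l$ increases by one. Hence
\[
\Big(\sum_l\wh{R_l}(\gamma)\Big)^2\le(1-2^{-1/2})^{-2}\max_l\wh{R_l}(\gamma)^2\le12\sum_l\wh{R_l}(\gamma)^2 .
\]
Summing over $\gamma$, we find
\begin{equation}\label{eq:rem}
\Big\|\frac1m\sum_{l=m+1}^{2m}R_l\Big\|_2\le\frac{\sqrt{48K}}{\lambda}\le\frac{7\sqrt K}\lambda .
\end{equation}
It remains to average \eqref{eq:expand} over $l$, integrate against $h$, and use \eqref{eq:rho}, \eqref{eq:rem} and $\norm h_2\le B_{2m}(h)$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

We use two copies of the model. The first supplies the suprema in \eqref{eq:supinside}. The second lets us test the same functions at every scale, so that Lemma \ref{lem:riesz} applies.

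\begin{proof}[Proof of Theorem \ref{th:main} in the model]
Let $G=G_{K,K}\times G_{K,1}$, and let $\cA$ be the space of continuous functions on $G$ with spectrum in $\cC_{K,K}\times\cC_{K,1}$. We denote the variables of the first factor by
\[
u_a\in\T,\quad y_a=(y_{a,1},\dots,y_{a,K})\in\T^K\qquad(1\le a\le K),
\]
and those of the second by $v_b,t_b\in\T$ $(1\le b\le K)$. We shall find $x_b\in\cA$ and linear functionals $\mu_b$ on $\cA$ such that
\begin{gather}
\norm{x_b}_\infty\le1,\qquad\mu_b(x_b)=1,\label{eq:model1}\\
\sum_b|\mu_b(F)|\le8\sqrt{\frac K{\log m}}\norm F_\infty,\qquad\sum_b|\mu_b(F)|^2\le\norm F_\infty^2\label{eq:model2}
\end{gather}
for all $F\in\cA$.

\textbf{Step 1.} We first use translations to pass from suprema in $y_a$ to suprema in the variables $v$.

Let $F\in\cA$. For fixed $(v,t)$, the function $F(\cdot,\cdot,v,t)$ belongs to $\cA_{K,K}$. By Lemma \ref{lem:local}(iii), the coefficient $\int F\,\overline{u_a}\,du$ is a function $F_a(y_a;v,t)$, and
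\begin{equation}\label{eq:step1a}
\sum_a\sup_{y_a}|F_a(y_a;v,t)|^2\le\norm F_\infty^2\qquad\text{for all }(v,t).
\end{equation}
For $w,t\in\T^K$ define
\[
H_a(w,t)=\int_{\T^K}F_a(w\overline v;v,t)\,dv .
\]
If $F$ is the character $u^\alpha y^\beta v^\gamma t^\kappa$ of $\cA$, then $H_a=w^\gamma t^\kappa$ when $\alpha=e_a$ and $\beta_a=\gamma$, and $H_a=0$ otherwise. By density, $H_a\in\cA_{K,1}$ for every $F\in\cA$, with $w$ and $t$ playing the roles of $u$ and $y$. By Jensen's inequality,
\[
\sup_w|H_a(w,t)|^2\le\int_{\T^K}\sup_{y_a}|F_a(y_a;v,t)|^2\,dv .
\]
Together with \eqref{eq:step1a}, this gives
\begin{equation}\label{eq:step1}
\sum_a\sup_w|H_a(w,t)|^2\le\norm F_\infty^2\qquad\text{for all }t\in\T^K .
\end{equation}

\textbf{Step 2.} We define $x_b$ and $\mu_b$ and verify \eqref{eq:model1}.

Let $\tau_a=e^{2\pi ia/K}$. Choose continuous functions $\psi_a:\T\to[0,1]$ with pairwise disjoint supports and $\psi_a(\tau_a)=1$. Put
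\[
x_b=v_b\sum_{a=1}^K\psi_a(t_b)\,u_a\,y_{a,b}.
\]
At each point at most one term is non-zero, so $\norm{x_b}_\infty\le1$. A character in the spectrum of the $a$th term has $a$ as its only active index in the first factor and $b$ as its only active index in the second. The exponents of $u_a$ and $v_b$ equal $1$. Hence $x_b\in\cA$.

For $F\in\cA$ set
\[
h_a(w)=H_a\big(w,(\tau_a,\dots,\tau_a)\big),\qquad\mu_b(F)=\frac1K\sum_{a=1}^K\wh{h_a}(e_b).
\]
If $F=x_b$, then $F_a=v_b\psi_a(t_b)y_{a,b}$. Thus $H_a=\psi_a(t_b)w_b$ and $h_a=w_b$ for every $a$, which gives $\mu_b(x_b)=1$.

\textbf{Step 3.} We claim that, for every $F\in\cA$ and $0\le l\le2m$,
\begin{equation}\label{eq:step3}
\frac1K\sum_{a=1}^KB_l(h_a)^2\le\norm F_\infty^2 .
\end{equation}

Let $I_1,I_2,\dots$ be the intervals of $\cD_l$; there are at most $K$ of them. Fix $s\in\{1,\dots,K\}$, and read the indices $i+s$ modulo $K$. Define $t\in\T^K$ by
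\[
t_b=\tau_{i+s}\qquad\text{for }b\in I_i .
\]
By Lemma \ref{lem:local}(i), the function $\E_{I_i}H_{i+s}(\cdot,t)$ depends on $t$ only through the coordinates $t_b$ with $b\in I_i$, all of which equal $\tau_{i+s}$. Consequently,
\[
\E_{I_i}H_{i+s}(\cdot,t)=\E_{I_i}h_{i+s},
\quad\text{and so}\quad
\norm{\E_{I_i}h_{i+s}}_\infty\le\sup_w|H_{i+s}(w,t)| .
\]
The indices $i+s$ are distinct, and the point $t$ is the same for all $i$. Hence \eqref{eq:step1} yields
\[
\sum_i\norm{\E_{I_i}h_{i+s}}_\infty^2\le\norm F_\infty^2 .
\]
As $s$ varies, each pair $(I_i,a)$ occurs exactly once. Averaging over $s$ proves \eqref{eq:step3}.

\textbf{Step 4.} We now deduce \eqref{eq:model2}.

By Lemma \ref{lem:local}(ii), $\wh{h_a}(-e_b)=0$, so Lemma \ref{lem:riesz} applies to each $h_a$. By \eqref{eq:step3} and the Cauchy--Schwarz inequality, $\frac1K\sum_aB_l(h_a)\le\norm F_\infty$ for every $l$. Therefore
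\[
\sum_b|\mu_b(F)|\le\frac1K\sum_a\sum_b|\wh{h_a}(e_b)|\le11\sqrt{\frac K{2\log m}}\norm F_\infty\le8\sqrt{\frac K{\log m}}\norm F_\infty .
\]
By Jensen's and Bessel's inequalities and \eqref{eq:step3} with $l=2m$,
\[
\sum_b|\mu_b(F)|^2\le\frac1K\sum_a\sum_b|\wh{h_a}(e_b)|^2\le\frac1K\sum_a\norm{h_a}_\infty^2\le\norm F_\infty^2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} on the polydisc]
Apply Lemma \ref{lem:transfer} with $s=2$, $\mathcal F=\{x_1,\dots,x_K\}$ and $\varepsilon=\frac12$. This is where $n\ge8$ is used. Put
\[
p_b=Px_b,\qquad\phi_b=\mu_b\circ Q .
\]
Since $P$ and $Q$ are contractions, $\norm{p_b}_\infty\le1$ and \eqref{eq:main} follows from \eqref{eq:model2}. The second estimate in \eqref{eq:model2} also gives $\norm{\mu_b}\le1$. Hence
\[
|\phi_b(p_b)-1|=|\mu_b(QPx_b-x_b)|\le\tfrac12 . \qedhere
\]
\end{proof}

\section{Applications: operators on the polydisc algebra}\label{sec:appl}

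\subsection{Solution to Problem A}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $p_b$ and $\phi_b$ be given by Theorem \ref{th:main}.

{\bf Item (i).} In $X_n^*$ we have $\norm{\phi_b}\ge\frac12$, while
\begin{equation}\label{eq:weak1}
\Big\|\sum_bc_b\phi_b\Big\|\le8\sqrt{\frac K{\log m}}\qquad\text{whenever }\max_b|c_b|\le1 .
\end{equation}
Thus the constant in the Orlicz property is at least $\frac1{16}\sqrt{\log m}$ for every $m$. The functionals $\phi_b$ are given by integration against trigonometric polynomials, so they belong to the predual of $H^\infty(\D^n)$.

{\bf Item (ii).} Put $\delta_m=8/\sqrt{\log m}$ and $\sigma=\min(1,2/q^\sharp)$. From \eqref{eq:main} and H\"older's inequality,
\[
\norm{(\phi_b(F))_{b\le K}}_q\le\delta_m^{\sigma}K^{1/q^\sharp}\norm F_\infty .
\]
For each $k\ge1$ choose $m_k$ with $\delta_{m_k}^\sigma\le4^{-k}$. Let $K_k=4^{m_k}$, and let $p_{k,b}$ and $\phi_{k,b}$ be the corresponding polynomials and functionals. The operator
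\[
TF=\big(2^kK_k^{-1/q^\sharp}\phi_{k,b}(F)\big)_{k\ge1,\;b\le K_k}
\]
is bounded from $X_n$ to $\ell^q$, because its $k$th block has norm at most $2^{-k}$.

Suppose that $T=VU$, where $U$ and $V$ are bounded and $V$ is defined on a Hilbert space. By Theorem \ref{th:fact} and the comment following it, there are $C<\infty$ and $g\ge0$ with $\norm g_{q^\sharp}\le1$ such that
\[
|(TF)_{k,b}|\le Cg_{k,b}\norm F_\infty\qquad\text{for all }F,k,b .
\]
Taking $F=p_{k,b}$, we get $2^{k-1}K_k^{-1/q^\sharp}\le Cg_{k,b}$. We now take the $\ell^{q^\sharp}$ norm over $b\le K_k$ and obtain $2^{k-1}\le C$ for every $k$, which is impossible.

{\bf Item (iii).} The operator $S_m\phi=K^{-1/2}(\phi(p_b))_{b\le K}$ from $X_n^*$ to $\ell^2$ is a contraction, and $\sum_b\norm{S_m\phi_b}\ge\frac12\sqrt K$. By \eqref{eq:weak1}, $\pi_1(S_m)\ge\frac1{16}\sqrt{\log m}$. Choose $m_k$ with $\pi_1(S_{m_k})\ge4^k$. Then $\bigoplus_k2^{-k}S_{m_k}$ is bounded and not $1$-summing.
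\end{proof}

\subsection{Solution to Problem B}
For $q>2$ the space $\ell^2(L^q(\T))$ has cotype $q$. The following result therefore shows that \eqref{eq:maurey} fails for $n\ge4$. Its proof resembles the scheme of \cite[Section 3]{ST}: we factorize, use translation invariance, and test on a randomized sum.

\begin{theorem}\label{th:maurey}
Let $n\ge4$ and $2<q<\infty$. There is a bounded operator $X_n\to\ell^2(L^q(\T))$ which is not $r$-summing for any $r<\infty$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:local}(iii), the map $T_NF=(F_j)_{j\le N}$ is a contraction from $\cA_{N,1}$ to $\ell^2(L^q(\T))$. We claim that, for each $1\le r<\infty$,
\begin{equation}\label{eq:pir}
\pi_r(T_N)\to\infty\qquad\text{as }N\to\infty .
\end{equation}

If $\pi_r(T_N)$ is finite, Theorem \ref{th:pietsch} gives a probability measure $\nu$ on $G_{N,1}$ such that $\norm{T_NF}^r\le\pi_r(T_N)^r\int|F|^r\,d\nu$. The left-hand side is unchanged when $F$ is translated. Averaging over all translations, we may replace $\nu$ by the Haar measure:
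\[
\norm{T_NF}\le\pi_r(T_N)\norm F_{L^r(G_{N,1})} .
\]
Let $0\neq\psi\in C(\T)$ and $F=N^{-1/2}\sum_ju_j\psi(y_j)\in\cA_{N,1}$. Then $\norm{T_NF}=\norm\psi_q$. By Lemma \ref{lem:khinchin},
\[
\norm F_r^r\lesssim_r\int_{\T^N}\Big(\frac1N\sum_{j=1}^N|\psi(y_j)|^2\Big)^{r/2}dy ,
\]
and the integral tends to $\norm\psi_2^r$ by the law of large numbers. Hence
\[
\frac{\norm\psi_q}{\norm\psi_2}\lesssim_r\liminf_{N\to\infty}\pi_r(T_N).
\]
Since $q>2$, the left-hand side can be made arbitrarily large, and \eqref{eq:pir} follows.

For each $k\ge1$ choose $N_k$ with $\pi_k(T_{N_k})>4^k$, and a finite family $(f_i)$ in $\cA_{N_k,1}$ which witnesses this inequality. Apply Lemma \ref{lem:transfer} with $s=1$ to this family, and call the resulting contractions $P_k$ and $Q_k$. If $\varepsilon$ is small enough, the family $(P_kf_i)$ shows that $\pi_k(T_{N_k}Q_k)>4^k$ on $X_n$. The operator
\[
T=\bigoplus_{k\ge1}2^{-k}T_{N_k}Q_k
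\]
is bounded from $X_n$ to $\ell^2(L^q(\T))$, and $\pi_r(T)\ge\pi_k(T)\ge2^k$ for every $k\ge r$.
\end{proof}

\subsection{Bilinear forms and quotients}
Every bounded bilinear form on the disc algebra extends to a bounded bilinear form on $C(\T)$; this is another consequence of Bourgain's work \cite{BourgainActa,BourgainBilinear}. In high dimensions the situation is different.

\begin{corollary}
Let $n\ge8$.
\begin{enumerate}[label=(\roman*)]
\item There is a bounded bilinear form on $A(\D^n)\times A(\D^n)$ which has no bounded bilinear extension to $C(\T^n)\times C(\T^n)$.
\item The space $X_n$ is not isomorphic to a quotient of a $C^*$-algebra.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Let $T:A(\D^n)\to\ell^1$ be the operator from Corollary \ref{cor:main}(ii), and let $\zeta_1,\zeta_2,\dots$ be distinct points of $\T$. Put
\[
\Lambda(F,G)=\sum_j(TF)_j\,G(\zeta_j,1,\dots,1).
\]
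This form is bounded. By the Rudin--Carleson theorem, any unimodular values at finitely many $\zeta_j$ are attained by a function of norm one in $A(\D)$. Hence
\[
\sup_{\norm G_\infty\le1}|\Lambda(F,G)|=\norm{TF}_1 .
\]
If $\Lambda$ had a bounded extension, Grothendieck's inequality \cite[Chapter 5]{Pisier} would give a probability measure $\nu$ on $\T^n$ with $|\Lambda(F,G)|\le C\norm F_{L^2(\nu)}\norm G_\infty$. Then $\norm{TF}_1\le C\norm F_{L^2(\nu)}$, and $T$ would factor through a Hilbert space.

(ii) The dual of a $C^*$-algebra has cotype $2$ \cite{TJ}, and this property passes to subspaces. The claim follows from Corollary \ref{cor:main}(i).
\end{proof}

\end{document}
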